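\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Dmid}{\mathcal{D}_{\mathrm{mid}}}

\title{Exponential Lower Bounds for Testing $k$-Monotonicity Adaptively}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every fixed $k\ge 4$ and $\eps\ge 1/n$, testing whether
$f\colon\zo^n\to\zo$ is $k$-monotone or $\eps$-far from $k$-monotone requires
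$2^{(1/\eps)^{\Omega(1)}}$ queries, even with adaptivity and two-sided error.
In particular, no tester makes $\poly(n/\eps)$ queries. The same holds for testing
freeness from any order pattern of length at least three on the hypercube. For a
distance parameter that depends only on $k$, we prove an adaptive lower bound of
$n^{\Omega(\log k)}$. The best previous adaptive lower bound was the one inherited
from monotonicity, which is below $\sqrt n$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A Boolean function $f\colon\zo^n\to\zo$ is \emph{$k$-monotone} if there is no chain
$z_1\le z_2\le\cdots\le z_{k+1}$ on which $f$ takes the values $1,0,1,0,\ldots$ in this
order. The case $k=1$ is monotonicity. By a theorem of Markov \cite{Mar58}, the
$(2^{t+1}-1)$-monotone functions are those computed by circuits with at most $t$
negation gates. An \emph{$\eps$-tester} for a property is a randomized algorithm with
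query access to $f$. With probability at least $2/3$, it must accept if $f$ has the
property and reject if $f$ is $\eps$-far from it.\footnote{That is, $f$ disagrees with
every function having the property on at least $\eps 2^n$ points. A tester is
\emph{non-adaptive} if it chooses all queries in advance, and \emph{one-sided} if it
never rejects a function with the property. Unless stated otherwise, testers may be
adaptive and two-sided.}

Monotonicity and its closest relative, unateness, were first studied in this model in
\cite{GGLRS00}, and both are now well understood. Monotonicity can be tested with
$\tilde O(\sqrt n/\eps^2)$ non-adaptive queries \cite{KMS15}, and for every $c>0$ there
is a constant $\eps$ for which adaptive testers need $\Omega(n^{1/2-c})$ queries
\cite{CCCPS25}. For unateness, adaptivity does help. Non-adaptive one-sided testers need
$\tilde\Omega(n)$ queries \cite{CWX17}, while Chen and Waingarten \cite{CW19} used binary
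search to obtain a nearly optimal tester with $\tilde O(n^{2/3}/\eps^2)$ queries. In both
problems a violation is witnessed by one or two edges. It is natural to ask how far
adaptivity can take us when the points of a witness may be far apart.

This is the situation for $k\ge2$. Canonne, Grigorescu, Guo, Kumar and Wimmer
\cite{CGGKW19} gave a tester with $2^{O(\sqrt n\log n\log(1/\eps))}$ queries. They asked
whether $\poly(n^k)$ queries suffice, and whether there are two-sided lower bounds beyond
those for monotonicity. Grigorescu, Kumar and Wimmer \cite{GKW19} proved that
non-adaptive one-sided testers need $2^{\Omega(\sqrt n)}$ queries already for $k=2$, and
Black \cite{Bla24} proved exponential bounds for testers that only see random samples.
These results leave room for an efficient adaptive tester. To our knowledge, the best
published lower bound against general testers comes from the reduction from
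monotonicity in \cite{CGGKW19}, and so it is below $\sqrt n$.

Our main result rules out such a tester for every $k\ge4$.

\begin{theorem}[Main]\label{thm:main}
Fix $k\ge4$. For every sufficiently small $\eps>0$ and every $n\ge1/\eps$, any
$\eps$-tester for $k$-monotonicity over $\zo^n$ makes $2^{\Omega(\eps^{-1/128})}$ queries.
\end{theorem}

The bound is superpolynomial in $n$ already at $\eps=1/\poly(\log n)$. At $\eps=1/n$,
together with the tester of \cite{CGGKW19}, it shows that the query complexity is
$2^{n^{\Theta(1)}}$. The case $k=7$ says that computability with two negation gates cannot
be tested with $\poly(n/\eps)$ queries. We have not tried to optimize the exponent $1/128$.

The proof also applies to order patterns \cite{NRRS17}. For a permutation $\pi$ of $[K]$,
a function $f\colon\zo^n\to\mathbb R$ is \emph{$\pi$-free} if there is no chain
$z_1<\cdots<z_K$ whose values are distinct and in the same relative order as
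$\pi(1),\ldots,\pi(K)$. For $K=2$ this is monotonicity or its reverse, which can be tested
with $O(n/\eps)$ queries \cite{CS13}. On a line, adaptivity is very effective for longer
patterns: every fixed monotone pattern can be tested with logarithmically many queries
\cite{BLW22}. It was asked in \cite{GKW19} which patterns are exponentially hard on the
hypercube. We show that the threshold for $\poly(n/\eps)$ testability lies between lengths
two and three.

\begin{theorem}\label{thm:patterns}
Fix a permutation $\pi$ of length $K\ge3$. The lower bound of Theorem~\ref{thm:main} holds
for testing $\pi$-freeness over $\zo^n$, even for functions with values in $[K]$.
\end{theorem}

Theorem~\ref{thm:main} says nothing when $\eps$ is a constant. In that regime we use a
different construction to show that the exponent of $n$ must grow with $k$.

\begin{theorem}\label{thm:const}
There is an absolute constant $c>0$ with the following property. For every fixed $k\ge2$
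there is an $\eps_k\ge2^{-O(k)}$, independent of $n$, such that any $\eps_k$-tester for
$k$-monotonicity over $\zo^n$ makes $\Omega(n^{c\log k})$ queries.
\end{theorem}

Two cases remain open. We do not know whether $\poly(n)$ adaptive queries suffice when $k$
and $\eps$ are both fixed, and we do not know whether $\poly(n/\eps)$ queries suffice for
$k=2$ or $k=3$.

\subsection{Technical overview}\label{sec:overview}

Let $F_1,F_2,F_3$ be subsets of three separated layers of the hypercube. The indicator of
their union is $4$-monotone exactly when no chain meets all three sets. We construct random
sets for which there is either no such chain, or a large and well-spread collection of them.
There are three steps, controlled by a parameter $r$.

\paragraph{A set whose upward closure is hidden.}
A \emph{cell} is specified by $a$ \emph{guard} variables, which must all be $1$, and $a$
\emph{action} variables, of which half or slightly more must be $0$. Sets of this kind, a
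random term in the sense of Talagrand \cite{Tal96} combined with a condition on the weight of
the action variables, underlie the non-adaptive lower bounds for tolerant testing in
\cite{CDLNS24}, which build on \cite{PRW22}. An adaptive algorithm that lands in a cell can
learn it by flipping variables, and we make no attempt to prevent this. What we hide is how
different cells overlap.

Let $I$ be a union of exponentially many cells. If the cells are independent, the upward
closure of $I$ is almost the whole cube. Suppose instead that they come in large
\emph{clusters}. The cells of a cluster use the same $a$ pairs of variables and differ in
which member of each pair is the guard. Their upward closures then merge about $r$ steps
above the cells, and the closure of $I$ is barely larger than $I$. To distinguish the two
cases one must find two cells of the same cluster, and this takes $2^{\Omega(r)}$ queries.

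\paragraph{Making the reachable set exponentially small.}
The first step does not yet give an exactly $k$-monotone function. To exclude all chains we
would have to delete the closure of $I$ from the next set. The algorithm could see these
deletions and follow them from one cell of a cluster to another. So we take $r^4$ independent
copies of $I$ on disjoint blocks of variables, and consider only moves that lower the number
of blocks lying in $I$ by at least $r$. This is about one standard deviation, so in the
independent case most points are endpoints of such a move. In the clustered case an endpoint
must lie just outside $I$ in $r$ different blocks. A given point does so with probability at
most $2^{-r}$.

\paragraph{Crossing two copies.}
The algorithm can still produce endpoints at will, by starting inside cells that it knows. The
last step makes this ability useless. A point of $F_2$ is a pair $(x,y)$. From $F_1$ to $F_2$
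only $x$ can move, and it moves in a copy of the construction drawn independently for each
$y$. From $F_2$ to $F_3$ only $y$ can move, and it moves in an upside-down copy drawn
independently for each $x$. In the clustered case we delete from $F_2$ the pairs that are
endpoints on both sides. After choosing $y$, the algorithm can find a suitable $x$. But this
$x$ selects a fresh copy, in which $y$ is suitable with probability at most $2^{-r}$. The
deletions are therefore never observed.

\paragraph{Constant distance.}
Holding a block of variables fixed between two layers costs a polynomial factor in the
distance. For Theorem~\ref{thm:const} we can afford this only when consecutive sets are a
constant number of steps apart. We start from a variant of the hard instance for monotonicity
of Belovs and Blais \cite{BB16}, and replace each of its values by an independent instance
that is as hard to evaluate as the one constructed so far. Each round doubles the number of
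layers and multiplies the query complexity by $n^{\Omega(1)}$.

\subsection{Organization}

Section~\ref{sec:prelim} reduces all three theorems to questions about chains through layered
sets. Section~\ref{sec:families} defines clustered and scattered families of cells and proves
three lemmas about them. Theorems~\ref{thm:main} and~\ref{thm:patterns} are proved in
Section~\ref{sec:main}. Theorem~\ref{thm:const} is proved in Section~\ref{sec:const}, with one
lemma deferred to Appendix~\ref{app:slab}.

\section{Preliminaries}\label{sec:prelim}

Random objects are written in bold. We write $|z|$ for the Hamming weight of $z$, $\bar z$
for its complement, $\mu$ for the uniform measure, and $\up(S)$ for the set of points that lie
above some point of $S$, including $S$ itself. The \emph{advantage} of an algorithm on two
input distributions is the absolute difference of its acceptance probabilities. To bound it,
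it suffices to consider deterministic algorithms.

We use the standard estimates that, for even $M$, every layer of $\zo^M$ has measure at most
$1/\sqrt M$, and every layer within $O(\sqrt M)$ of the middle has measure
$\Omega(1/\sqrt M)$. Adding dummy variables preserves $k$-monotonicity and $\pi$-freeness, and
does not decrease the distance to either. So a lower bound in one dimension holds in all
larger dimensions.

\subsection{Layered systems}

\begin{definition}
Fix weights $h_1,\ldots,h_K$ with $h_{t+1}\ge h_t+2$. A \emph{$K$-layer system} in $\zo^n$
consists of sets $F_1,\ldots,F_K$, where all points of $F_t$ have weight $h_t$. A query to the
system asks whether a given point lies in $F_1\cup\cdots\cup F_K$.

A \emph{path} is a chain $z_1<\cdots<z_K$ with $z_t\in F_t$ for all $t$. A \emph{flow of
congestion $D$} is a random chain $\bm z_1<\bm z_1'<\cdots<\bm z_K<\bm z_K'$ with
$\bm z_t\in F_t$ and $|\bm z_t'|=h_t+1$, in which each of the $2K$ entries takes any given
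value with probability at most $D2^{-n}$.
\end{definition}

Let $f$ be the indicator of $F_1\cup\cdots\cup F_K$. For a permutation $\pi$ of length
$K\ge3$, define $f_\pi(z)=\pi(t)$ for $z\in F_t$. On all other points, let $f_\pi(z)=\pi(K)$
if $|z|\le h_2$ and $f_\pi(z)=\pi(1)$ if $|z|>h_2$. A query to $f$ or to $f_\pi$ costs one
query to the system.

\begin{lemma}\label{lem:layers}
Let $k\in\{2K-2,2K-1\}$.
\begin{enumerate}
\item If the system has no path, then $f$ is $k$-monotone and $f_\pi$ is $\pi$-free.
\item If it has a flow of congestion $D$, then every $k$-monotone function disagrees with $f$
on at least $2^n/(2KD)$ of the points used by the flow. The same holds for $\pi$-free
functions and $f_\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A chain violating $k$-monotonicity contains $K$ distinct points where $f=1$. They lie in
distinct layers, so they form a path. Since $f_\pi$ takes values in $[K]$, an occurrence of
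$\pi$ is a chain $z_1<\cdots<z_K$ with $f_\pi(z_t)=\pi(t)$. This forces $z_t\in F_t$ for
$2\le t\le K-1$. Then $|z_1|<h_2<|z_K|$, which forces $z_1\in F_1$ and $z_K\in F_K$.

For the second part, $f$ takes the values $1,0,\ldots,1,0$ on the $2K$ points of the flow, and
$f_\pi$ has an occurrence of $\pi$ on $\bm z_1,\ldots,\bm z_K$. So the set $S$ of disagreements
always meets the random chain. A union bound gives $1\le2KD2^{-n}|S|$, and we may discard from
$S$ the points that the flow never uses.
\end{proof}

\section{Clustered and Scattered Families}\label{sec:families}

In this section and the next, $r$ is a sufficiently large even integer and
\[
a=r^{20},\qquad m=a^3,\qquad N=2^{a/2-r},\qquad J=r^4\,2^a/N.
\]

\subsection{Cells and families}

A \emph{frame} is an injective map $\phi\colon[a]\times\zo\to[m]$, which we view as $a$ pairs
of variables. A \emph{key} is a string $\kappa\in\zo^a$. Given both, the \emph{action}
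variables are $\phi(i,\kappa_i)$ and the \emph{guards} are $\phi(i,1-\kappa_i)$, for
$i\in[a]$. The \emph{cell} $U(\phi,\kappa)$ consists of the points of $\zo^m$ in which every
guard is $1$ and the number of action variables equal to $0$ lies in $[a/2,\,a/2+r^4)$.

Every cell has measure $2^{-a}\rho$, where $\rho=\Pr[a/2\le\Bin(a,1/2)<a/2+r^4]$ satisfies
$\Omega(r^{-6})\le\rho\le r^{-6}$. Call $z\in\zo^m$ \emph{balanced} if
$\big||z|-m/2\big|\le a^2$.

\begin{definition}
A \emph{family} consists of $J$ groups of $N$ cells each. All $JN$ keys are uniform and
independent. In a \emph{scattered} family, every cell has its own uniformly random frame. In a
\emph{clustered} family, every group has one uniformly random frame, shared by its cells. The
frames are independent of each other and of the keys. The \emph{set of the family}, denoted
$\bm I$, consists of the balanced points that lie in at least one cell.
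\end{definition}

The sum of the measures of the cells is
\[
\lambda:=JN2^{-a}\rho=r^4\rho,\qquad\text{so}\qquad \Omega(r^{-2})\le\lambda\le r^{-2}.
\]

\begin{fact}\label{fact:pattern}
Let $z$ be balanced and let $\bm\phi$ be a uniformly random frame. The $2a$ bits of $z$ read
by $\bm\phi$ form any given pattern with probability at most $e^52^{-2a}$. In particular, a
random cell contains $z$ with probability at most $e^5\lambda/(JN)$.
\end{fact}

\begin{proof}
Choosing the variables of the frame one at a time bounds the probability by
$\big((m/2+a^2)/(m-2a)\big)^{2a}\le e^52^{-2a}$. For a given key, the cell corresponds to
$2^a\rho$ patterns.
\end{proof}

\subsection{The two kinds of families are indistinguishable}

\begin{lemma}\label{lem:indist}
An algorithm making $Q$ membership queries to $\bm I$ has advantage at most $2Q^22^{-r}$ in
distinguishing a clustered family from a scattered one. Suppose instead that it has access to
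any number of independent families, all clustered or all scattered, and makes $Q$ queries in
total. Then its advantage is at most $2Q^32^{-r}$.
\end{lemma}

\begin{proof}
We may assume that only balanced points are queried. We strengthen the oracle so that it
\emph{reveals} every cell containing the query, by giving its group, its index in the group,
its frame and its key.

Fix a frame $\phi$ and a point $z$. If $z\in U(\phi,\kappa)$, then at least $a/2$ pairs contain
a zero of $z$. In each such pair the guard must be the other variable, which determines one
bit of $\kappa$. Hence
\begin{equation}\label{eq:key}
\Pr_{\bm\kappa}\big[z\in U(\phi,\bm\kappa)\big]\le2^{-a/2}=2^{-r}/N.
\end{equation}
Let $p$ be the maximum, over balanced $z$, of the probability that a random cell contains $z$.
Then $Np\le2^{-r}$ by (\ref{eq:key}), and $JNp\le1$ by Fact~\ref{fact:pattern}.

Call a transcript $T$ \emph{simple} if it reveals at most one cell of each group, and let
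$R(T)$ be the number of cells it reveals. Let $P_{\rm cl}$ and $P_{\rm sc}$ be the two
distributions of the transcript. We claim that for simple $T$,
\begin{equation}\label{eq:ratio}
P_{\rm cl}(T)\ge\big(1-R(T)\,Q2^{-r}\big)\,P_{\rm sc}(T).
\end{equation}
The transcript $T$ occurs exactly when the revealed cells have the stated frames and keys and
every other cell avoids the queries of $T$. In both distributions the probability of this
event is a product over groups. Let $q_\phi$ be the probability over $\bm\kappa$ that
$U(\phi,\bm\kappa)$ contains a query of $T$.
\begin{itemize}
\item A group with no revealed cell contributes $\E[(1-q_{\bm\phi})^N]$ to $P_{\rm cl}(T)$ and
$(1-\E[q_{\bm\phi}])^N$ to $P_{\rm sc}(T)$. By Jensen's inequality, the first is at least the
second.
\item Suppose a group has one revealed cell, with frame $\phi$. Let $\omega$ be the probability
of drawing its frame and key. The group contributes at most $\omega$ to $P_{\rm sc}(T)$. It
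contributes $\omega(1-q_\phi)^{N-1}$ to $P_{\rm cl}(T)$, which is at least
$\omega(1-Q2^{-r})$ by (\ref{eq:key}).
\end{itemize}
This proves (\ref{eq:ratio}). The advantage is therefore at most
\[
\Pr_{\rm sc}[\bm T\text{ is not simple}]+Q2^{-r}\cdot\E_{\rm sc}[R(\bm T)].
\]

Now consider a scattered family. Until a given cell is revealed, the run is the same as the
run with that cell deleted, and the latter is independent of the cell. So each cell is revealed
with probability at most $Qp$, and $\E_{\rm sc}[R(\bm T)]\le JNQp\le Q$.

Next suppose that cells $A$ and $B$ are both revealed, $A$ no later than $B$. Then $A$ contains
a query of the run with both deleted, and $B$ contains a query of the run with only $B$ deleted.
The first event has probability at most $Qp$. Given all cells other than $B$, the first event
is determined and the second has probability at most $Qp$. Summing over ordered pairs within
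groups, $\bm T$ fails to be simple with probability at most $JN^2(Qp)^2\le Q^22^{-r}$. This
proves the first statement.

For the second, number the families in the order in which they are first queried. Since they
are independent and identically distributed, we may assume that there are only $Q$ of them.
Replace them one at a time and apply the first statement.
\end{proof}

\subsection{The upward closure of a family}

The next two lemmas show that the closures of the two kinds of families are very different.

\begin{lemma}\label{lem:thin}
For a clustered family and any fixed balanced $z$, we have
$\Pr[z\in\up(\bm I)\setminus\bm I]=O(r^{-5})$.
\end{lemma}

\begin{proof}
Suppose $z\notin\bm I$ lies above a point of a cell. Since $z$ is balanced, it is not in that
cell. So the zeros of $z$ in the frame of the cell are all action variables, and their number
$j$ is less than $a/2$.

Fix the keys of one group and count the patterns on its frame that can arise in this way. Each
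$j$ with $a/2-r\le j<a/2$ contributes at most $N\binom a{a/2}$ patterns. For smaller $j$ we
ignore the keys and use only that each pair contains at most one zero. These values of $j$
contribute at most
\[
\sum_{j<a/2-r}\binom aj2^j\le\binom a{a/2}2^{a/2-r}=N\binom a{a/2}
\]
patterns. The total is at most $(r+1)N2^a/\sqrt a$. By Fact~\ref{fact:pattern} and a union
bound over groups, the probability is at most $e^5(r+1)JN2^{-a}/\sqrt a=O(r^{-5})$.
\end{proof}

\begin{lemma}\label{lem:wide}
For every outcome $I$ of a scattered family there is a random pair $(\bm u,\bm w)$, with
$\bm w$ uniform in $\zo^m$ and $\bm u\in\zo^m\cup\{\bot\}$, such that:
\begin{enumerate}
\item If $\bm u\ne\bot$, then $\bm u\le\bm w$, $\bm u\in I$ and $\bm w\notin I$.
\item $\Pr[\bm u=z]\le2^{-m}/\lambda$ for every $z\in\zo^m$.
\item Averaged over the family, $\Pr[\bm u=\bot]=O(r^{-2})$.
\end{enumerate}
Consequently, $(1-O(r^{-2}))\lambda\le\E[\mu(\bm I)]\le\lambda$.
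\end{lemma}

\begin{proof}
Pick one of the $L=JN$ cells uniformly, and a uniform point $\bm u'$ in it. At most $a/2$
action variables of $\bm u'$ are $1$. Draw $\bm H\sim\Bin(a,1/2)$, and raise uniformly chosen
action variables until exactly $\max\{\bm H,a-\bm H\}$ of them are $1$. Call the resulting
point $\bm w'$.

We show that $\bm w'$ is close to uniform. Let $\psi_i$ be its density with respect to $\mu$
when cell $i$ is picked, and let $\psi=\frac1L\sum_i\psi_i$. The function $\psi_i$ depends only
on the variables of frame $i$. It is at most $2^{a+1}$, and it vanishes unless all guards of
cell $i$ are $1$. Let $o_{ij}$ be the number of variables shared by frames $i$ and $j$. Then
$\langle\psi_i,\psi_j\rangle=1$ if $o_{ij}=0$, and
$\langle\psi_i,\psi_j\rangle\le4\cdot2^{o_{ij}}$ always. Thus
\[
\langle\psi_i,\psi_j\rangle-1\le8(2^{o_{ij}}-1),\qquad\text{and also}\qquad
\langle\psi_i,\psi_i\rangle\le4\cdot2^a .
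\]
For $i\ne j$ the frames are independent. Counting the subsets of frame $i$ that lie in frame
$j$ gives $\E[2^{o_{ij}}]\le(1+2a/m)^{2a}=1+O(1/a)$. Therefore, over the family,
\[
\E\big[\|\psi-1\|_2^2\big]\le\frac{4\cdot2^a}{L}+O(1/a)=O(r^{-4}).
\]
So we can couple $\bm w'$ with a uniform point $\bm w$ such that, averaged over the family,
$\Pr[\bm w\ne\bm w']=O(r^{-2})$.

Set $\bm u=\bm u'$ if $\bm w=\bm w'$, $\bm w\notin I$, and $\bm u'$ is balanced and lies in
exactly one cell. Otherwise set $\bm u=\bot$. The first property is immediate. The second
holds because a point lying in exactly one cell equals $\bm u'$ with probability
$2^{-m}/\lambda$.

For the third, $\Pr[\bm w\in I]\le\lambda$, and $\bm u'$ is unbalanced with probability
$O(1/a)$ by Chebyshev's inequality. The cells that were not picked are independent of
$\bm u'$. So by Fact~\ref{fact:pattern}, $\bm u'$ is balanced and lies in one of them with
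probability at most $e^5\lambda$. All of these terms are $O(r^{-2})$.

Finally, the first two properties give $\lambda\Pr[\bm u\ne\bot]\le\mu(I)$, and
$\mu(I)\le\lambda$ always holds.
\end{proof}

\section{The Main Lower Bound}\label{sec:main}

We prove the following statement about layered systems.

\begin{lemma}\label{lem:main}
Fix $K\ge3$. For every sufficiently large even $r$ there are distributions $\Dyes$ and $\Dno$
over $K$-layer systems, with the same weights and in the same dimension $n_0\le3r^{128}$, such
that:
\begin{enumerate}
\item A system drawn from $\Dyes$ has no path.
\item With probability at least $0.98$, a system drawn from $\Dno$ has a flow of congestion
$O(r^{128})$.
\item Every algorithm making at most $2^{r/4}$ queries has advantage $o(1)$ on $\Dyes$ and
$\Dno$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:patterns} assuming Lemma~\ref{lem:main}]
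For Theorem~\ref{thm:main} take $K=\lfloor k/2\rfloor+1$, and for Theorem~\ref{thm:patterns}
let $K$ be the length of $\pi$. Let $r$ be the largest even integer with $r^{128}\le c_K/\eps$,
where $c_K\le1/3$ is a sufficiently small constant. Then $n_0\le n$. By
Lemma~\ref{lem:layers}, the function obtained from $\Dyes$ always has the property, and the
function obtained from $\Dno$ is $\eps$-far from it with probability at least $0.98$. An
$\eps$-tester thus has advantage at least $1/3-0.02$, so it makes more than $2^{r/4}$ queries.
\end{proof}

\subsection{Boards}

Let $s=r^4$ and $d=sm=r^{64}$. Put $\tau=s\lambda$, so that $\Omega(r^2)\le\tau\le r^2$. A
clustered (or scattered) \emph{board} is a tuple $(\bm I_1,\ldots,\bm I_s)$ of the sets of $s$
independent clustered (or scattered) families. We split $z\in\zo^d$ into blocks
$z_1,\ldots,z_s\in\zo^m$. Given a board, the \emph{score} of $z$ is the number of $i$ with
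$z_i\in I_i$. We say that $z$ is
\begin{itemize}
\item \emph{high} if its score is at least $\tau+21r$;
\item \emph{low} if all its blocks are balanced and its score is at most $\tau+20r$;
\item \emph{shadowed} if all its blocks are balanced and $z_i\in\up(I_i)\setminus I_i$ for at
least $r$ indices $i$.
\end{itemize}

\begin{claim}\label{clm:shadow}
If $u\le z$, $u$ is high and $z$ is low, then $z$ is shadowed. On a random clustered board,
any fixed $z$ is shadowed with probability at most $2^{-r}$.
\end{claim}

\begin{proof}
The scores of $u$ and $z$ differ by at least $r$, so at least $r$ indices have $u_i\in I_i$ and
$z_i\notin I_i$. This is the first statement. By Lemma~\ref{lem:thin} and the independence of
the families, the probability in the second is at most
$\binom sr\,(O(r^{-5}))^r\le(O(1/r))^r\le2^{-r}$.
\end{proof}

\begin{claim}\label{clm:descend}
For every outcome of a scattered board there is a random pair $(\bm u,\bm z)$, with $\bm z$
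uniform in $\zo^d$ and $\bm u\in\zo^d\cup\{\bot\}$, such that:
\begin{enumerate}
\item If $\bm u\ne\bot$, then $\bm u\le\bm z$, $\bm u$ is high and $\bm z$ is low.
\item $\Pr[\bm u=u]=O(2^{-d})$ for every $u\in\zo^d$.
\item Averaged over the board, $\Pr[\bm u=\bot]\le1/200$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\ell=41r$ and choose a uniformly random $\ell$-subset $\bm S$ of $[s]$. For $i\in\bm S$,
draw $(\bm u_i,\bm z_i)$ from Lemma~\ref{lem:wide} applied to $I_i$. For $i\notin\bm S$, let
$\bm u_i=\bm z_i$ be uniform. These draws are independent, so $\bm z$ is uniform. Set
$\bm u=\bot$ if some $\bm u_i$ is $\bot$, or some block of $\bm z$ is unbalanced, or the score
of $\bm z$ differs from $\tau$ by more than $20r$. Otherwise let
$\bm u=(\bm u_1,\ldots,\bm u_s)$. In that case the score of $\bm u$ exceeds that of $\bm z$ by
exactly $\ell$, so it lies in $[\tau+21r,\tau+61r]$. This gives the first property.

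Let $u$ have score $j\le\tau+61r$. For $\bm u=u$ to hold, $\bm S$ must be a subset of the $j$
indices with $u_i\in I_i$. Hence
\[
\Pr[\bm u=u]\le\frac{\binom j\ell}{\binom s\ell}\cdot\lambda^{-\ell}\,2^{-d}
\le\Big(\frac j{s\lambda}\Big)^{\ell}2^{-d}
\le\Big(1+\frac{61r}\tau\Big)^{41r}2^{-d}=O(2^{-d}).
\]

Averaged over the board, the first two reasons for setting $\bm u=\bot$ have total probability
$O(\ell r^{-2}+s/a)=o(1)$. The score of $\bm z$ is then binomial. By Lemma~\ref{lem:wide} its
mean is $\tau-O(1)$ and its variance is at most $r^2$. So by Chebyshev's inequality, the third
reason has probability at most $1/300$.
\end{proof}

\subsection{The distributions $\Dyes$ and $\Dno$}

Let $M=d^2$ and $n_0=2d+2M$. We write a point of $\zo^{n_0}$ as $(x,\alpha,y,\beta)$, with
$x,y\in\zo^d$ and $\alpha,\beta\in\zo^M$. Its \emph{position} is the pair
\[
\big(\,|x|+|\alpha|-M/2,\ \ |y|+|\beta|-M/2\,\big).
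\]
For every $y\in\zo^d$ draw a \emph{row board} $\bm R_y$, and for every $x\in\zo^d$ draw a
\emph{column board} $\bm C_x$, all independently. Define:
\begin{itemize}
\item $F_1$: the points with position $(-2d,0)$ such that $x$ is high on $\bm R_y$;
\item $F_2$: the points with position $(0,0)$ such that $x$ is low on $\bm R_y$ and $\bar y$ is
low on $\bm C_x$;
\item $F_3$: the points with position $(0,2d)$ such that $\bar y$ is high on $\bm C_x$;
\item $F_t$, for $4\le t\le K$: all points of weight $M+2d+2(t-3)$.
\end{itemize}
The sets $F_1,F_2,F_3$ lie in the layers $M-2d$, $M$ and $M+2d$, so this is a $K$-layer system.

In $\Dno$ all boards are scattered. In an auxiliary distribution $\Dmid$ all boards are
clustered. Call a pair $(x,y)$ a \emph{crossing} if $x$ is shadowed on $\bm R_y$ and $\bar y$
is shadowed on $\bm C_x$. To draw from $\Dyes$, draw from $\Dmid$ and delete from $F_2$ every
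point for which $(x,y)$ is a crossing.

\subsection{Proof of Lemma~\ref{lem:main}}

The three parts of the lemma are the next three claims.

\begin{claim}
A system drawn from $\Dyes$ has no path.
\end{claim}

\begin{proof}
Suppose $z_1<z_2<z_3$ with $z_t\in F_t$, and write $z_2=(x,\alpha,y,\beta)$. The positions of
$z_1$ and $z_2$ agree in the second entry. Since $z_1\le z_2$, these points have the same $y$
and $\beta$. So $z_1$ gives a point $u\le x$ that is high on $R_y$, while $x$ is low on $R_y$.
By Claim~\ref{clm:shadow}, $x$ is shadowed on $R_y$.

Similarly, $z_2$ and $z_3$ have the same $x$, and $z_3$ gives a point $v\ge y$ such that
$\bar v$ is high on $C_x$. Since $\bar v\le\bar y$ and $\bar y$ is low on $C_x$, the point
$\bar y$ is shadowed on $C_x$. Thus $(x,y)$ is a crossing, and $z_2$ was deleted from $F_2$,
a contradiction.
\end{proof}

\begin{claim}
With probability at least $0.98$, a system drawn from $\Dno$ has a flow of congestion $O(M)$.
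\end{claim}

\begin{proof}
Fix the boards and draw $(\bm x,\bm y)$ uniformly. Draw $\bm u$ from the pair of
Claim~\ref{clm:descend} for the board $R_{\bm y}$, conditioned on its second entry being
$\bm x$. Draw $\bar{\bm v}$ from the pair for $C_{\bm x}$, conditioned on its second entry being
$\bar{\bm y}$. Given $\bm y$, the point $\bm x$ is uniform, so $(\bm u,\bm x)$ has exactly the
distribution in the claim. The same holds for $(\bar{\bm v},\bar{\bm y})$ given $\bm x$.

Averaged over the boards, one of the two draws is $\bot$ with probability at most $1/100$. By
Markov's inequality, with probability at least $0.98$ the boards are such that this happens
with probability at most $1/2$. Fix such boards, and condition on neither draw being $\bot$.
Each of $(\bm u,\bm y)$, $(\bm x,\bm y)$ and $(\bm x,\bm v)$ then takes any given value with
probability $O(2^{-2d})$.

Independently, draw two uniformly random maximal chains $(\bm\alpha_j)$ and $(\bm\beta_j)$ in
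$\zo^M$, indexed by weight. Let
\begin{align*}
\bm z_1&=\big(\bm u,\ \bm\alpha_{M/2-2d-|\bm u|},\ \bm y,\ \bm\beta_{M/2-|\bm y|}\big),\\
\bm z_2&=\big(\bm x,\ \bm\alpha_{M/2-|\bm x|},\ \bm y,\ \bm\beta_{M/2-|\bm y|}\big),\\
\bm z_3&=\big(\bm x,\ \bm\alpha_{M/2-|\bm x|},\ \bm v,\ \bm\beta_{M/2+2d-|\bm v|}\big).
\end{align*}
Then $\bm z_t\in F_t$. The index of $\bm\alpha$ grows by at least $2d-d=d$ from $\bm z_1$ to
$\bm z_2$, and so does the index of $\bm\beta$ from $\bm z_2$ to $\bm z_3$. Hence these points
form a chain. Obtain $\bm z_1'$ from $\bm z_1$ by advancing $\bm\alpha$ one step, and
$\bm z_2'$ from $\bm z_2$ by advancing $\bm\beta$ one step. Obtain
$\bm z_3',\bm z_4,\ldots,\bm z_K'$ from $\bm z_3$ by advancing $\bm\beta$ one step at a time.

All indices used are within $3d+2K=O(\sqrt M)$ of $M/2$. So, given
$(\bm u,\bm x,\bm y,\bm v)$, the two auxiliary blocks of each point are independent and uniform
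in layers of measure $\Omega(1/\sqrt M)$. Each point therefore takes any given value with
probability $O(M2^{-n_0})$.
\end{proof}

\begin{claim}
An algorithm making $Q\le2^{r/4}$ queries has advantage $o(1)$ on $\Dyes$ and $\Dno$.
\end{claim}

\begin{proof}
In $\Dmid$ and $\Dno$, a query to the system can be answered with at most $2s$ membership
queries to the underlying families. By Lemma~\ref{lem:indist}, the advantage on these two
distributions is at most $2(2sQ)^32^{-r}=o(1)$.

Now use the same boards for $\Dmid$ and $\Dyes$. The two runs agree until the algorithm queries
a point for which $(x,y)$ is a crossing. We bound the probability of this in the run on $\Dmid$.
Let $(\bm x^j,\bm y^j)$ be the pair in the $j$th query, and after that query reveal the entire
boards $\bm R_{\bm y^j}$ and $\bm C_{\bm x^j}$. The revealed boards determine all answers. So
when a value of $x$ appears for the first time, its column board is independent of all queries
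made up to and including that moment. The same holds for values of $y$ and row boards.

Suppose some queried pair $(x,y)$ is a crossing. Say that $x$ first appears in query $j$, and
$y$ first appears in query $j'$. If $j'\le j$, then the fresh board $\bm C_{\bm x^j}$ shadows
one of the complements of $\bm y^1,\ldots,\bm y^j$. By Claim~\ref{clm:shadow}, for each $j$
this has probability at most $Q2^{-r}$. The case $j\le j'$ is symmetric. So a crossing is
queried with probability at most $2Q^22^{-r}=o(1)$.
\end{proof}

\section{The Lower Bound for Constant Distance}\label{sec:const}

We now prove Theorem~\ref{thm:const}. This section does not use Sections~\ref{sec:families}
and~\ref{sec:main}, and we reuse their letters. Fix $k\ge2$ and let $K=\lfloor k/2\rfloor+1$.
Let $m$ be a sufficiently large even square, and let $q=\lfloor m^{1/7}\rfloor$.

\subsection{Simulators}

We need a notion of hardness that multiplies under composition. The following one is in the
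spirit of sabotage complexity \cite{BK18} and conflict complexity \cite{GLSS19}.

\begin{definition}
Let $\bm G_0$ and $\bm G_1$ be random oracles. A \emph{simulator} for the pair is a randomized
procedure that answers queries and may at some point \emph{look} at a bit $b$. For each $b$ and
each algorithm, the transcript must be distributed as it is with the oracle $\bm G_b$.

The simulator has \emph{leakage $p$} if, for every randomized algorithm making a bounded number
of queries, it looks with probability at most $p\cdot\E[\bm N]$. Here $\bm N$ is the number of
queries up to and including the one during which it looks, or the total number of queries if
it never looks.
\end{definition}

Nothing depends on $b$ before the simulator looks. So leakage $p$ implies that every $Q$-query
algorithm has advantage at most $pQ$.

\subsection{The base instance}

The base instance is a Talagrand function, as in \cite{BB16}. As in \cite{CCCPS25}, its pieces
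are constant in one case, and dictators or anti-dictators in the other.

Draw $2^{\sqrt m}$ terms $\bm T_i$, each the conjunction of $\sqrt m$ independent uniformly
random variables of $\zo^m$. For each $i$ draw a uniform bit $\bm c_i$ and a uniform index
$\bm\sigma_i\in[m]$. Call $x$ \emph{central} if $\big||x|-m/2\big|\le\sqrt m$. Let $\bm H_i$ be
the set of central points that satisfy $\bm T_i$ and no other term. For $b\in\zo$, define
\[
\bm G_b(x)=\bm c_i\oplus(b\cdot x_{\bm\sigma_i})\quad\text{if }x\in\bm H_i,
\]
and $\bm G_b(x)=\bot$ if $x$ lies in no $\bm H_i$. Comparable points cannot lie in different
sets $\bm H_i$. So there are no $u\le v$ with $\bm G_0(u)=1$ and $\bm G_0(v)=0$.

Call $u$ \emph{good} if $|u|$ is even and, for some $i$, we have $u\in\bm H_i$, $\bm c_i=1$,
$u_{\bm\sigma_i}=0$, and the point $v$ obtained from $u$ by raising coordinate $\bm\sigma_i$
also lies in $\bm H_i$. We call $v$ the \emph{partner} of $u$. Then $\bm G_1(u)=1$ and
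$\bm G_1(v)=0$, and $v$ determines $u$.

\begin{lemma}\label{lem:base}
The expected measure of the good points is at least an absolute constant $c_0>0$. The pair
$(\bm G_0,\bm G_1)$ has a simulator with leakage $2/q$.
\end{lemma}

\begin{proof}
A central point satisfies a given term with probability between $e^{-3}2^{-\sqrt m}$ and
$e^22^{-\sqrt m}$. Fix $u$ of even weight within $\sqrt m-1$ of $m/2$. Such points have constant
measure. For each $i$, with probability $\Omega(2^{-\sqrt m})$ the point $u$ satisfies
$\bm T_i$, we have $\bm c_i=1$ and $u_{\bm\sigma_i}=0$, and $v$ satisfies no other term. These
events are disjoint and each implies that $u$ is good. This proves the first statement.

The simulator draws the terms, the indices $\bm\sigma_i$ and uniform bits $\bm c_i'$. It answers
$\bot$ outside the sets $\bm H_i$. On a query $x\in\bm H_i$, let $x'$ be the first query that
fell in $\bm H_i$. If $x$ and $x'$ agree at $\bm\sigma_i$, it answers $\bm c_i'$. Otherwise it
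looks and answers $\bm c_i'\oplus b$. This is an exact simulation, since
$\bm c_i'\oplus(b\cdot x'_{\bm\sigma_i})$ is a fresh uniform bit when $\bm H_i$ is first hit.

Fix a deterministic algorithm and consider its first $q$ queries in the run with $b=0$. This
run is independent of the $\bm\sigma_i$. Let $\Delta=3q\sqrt m$. We claim that, except with
probability $e^{-q}$, no two of these queries lie in the same $\bm H_i$ at distance more than
$\Delta$.

To see this, fix $i$, the other terms and all bits $\bm c'_j$. Each answer is then determined
by whether the query satisfies $\bm T_i$, so there are at most $2^q$ possible query sequences.
Two central points at distance more than $\Delta$ share at most $m/2+\sqrt m-\Delta/2$ ones.
They both satisfy $\bm T_i$ with probability at most $2^{-\sqrt m}e^{2-3q}$. A union bound over
$i$, sequences and pairs gives $2^qq^2e^{2-3q}\le e^{-q}$, as claimed.

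It follows that the simulator looks during the first $q$ queries with probability at most
$e^{-q}+q\Delta/m\le1/q$. If the algorithm makes at least one query, the total probability of
looking is therefore at most $1/q+\Pr[\bm N>q]\le2\E[\bm N]/q$. If it makes none, the
probability is $0$. Averaging extends the bound to randomized algorithms.
\end{proof}

\subsection{The recursive construction}

For $j\ge1$, a \emph{$j$-stage instance} consists of sets
$E_1,\ldots,E_j\subseteq(\zo^m)^{j-1}$, accessed by membership queries. We refer to the $j-1$
blocks of a point as \emph{registers}. A \emph{route} is a sequence $X^1,\ldots,X^j$ with
$X^t\in E_t$, in which $X^{t+1}$ is obtained from $X^t$ by raising one bit of register $t$.

We define random $j$-stage instances of \emph{type} $0$ and of \emph{type} $1$. For $j=1$ the
domain is a single point, which belongs to $E_1$ exactly when the type is $1$. For $j\ge2$, let
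$j_1=\lfloor j/2\rfloor$ and $j_2=j-j_1$. Write a point as $(X_L,x,X_R)$, where $x$ is register
$j_1$. To draw an instance of type $b$, first draw $\bm G_b$. Then, independently for every
$x\in\zo^m$, draw
\begin{itemize}
\item a $j_1$-stage instance $\bm L_x$, of type $1$ if $\bm G_b(x)=1$ and of type $0$
otherwise;
\item a $j_2$-stage instance $\bm R_x$, of type $1$ if $\bm G_b(x)=0$ and of type $0$
otherwise.
\end{itemize}
For $t\le j_1$, put $(X_L,x,X_R)$ in $E_t$ if $X_L$ lies in the $t$th set of $\bm L_x$. For
$t>j_1$, put it in $E_t$ if $X_R$ lies in the $(t-j_1)$th set of $\bm R_x$.

\begin{lemma}\label{lem:rec}
For every $j\ge1$:
\begin{enumerate}
\item An instance of type $0$ has no route.
\item An instance of type $1$ has a collection of routes, each starting with all registers of
even weight, such that for every $t$ their $t$th points are distinct. The expected size of the
collection is at least $c_0^{\,j-1}2^{(j-1)m}$.
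\item The two types have a simulator with leakage $(2/q)^{\lfloor\log_2j\rfloor}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction. The case $j=1$ is immediate, with a simulator that looks on the first query.

Along a route, register $j_1$ has one value $u$ for the first $j_1$ points and one value
$v\ge u$ afterwards. The route therefore gives routes of $\bm L_u$ and of $\bm R_v$. By
induction both have type $1$, so $\bm G_b(u)=1$ and $\bm G_b(v)=0$. This forces $b=1$, proving
the first part.

For the second part, take a good $u$ with partner $v$, a route from the collection for
$\bm L_u$, and a route from the collection for $\bm R_v$. Follow the first route, move from $u$
to $v$, and then follow the second. For each $t$, the $t$th point determines $u$ and $v$. By
induction it then determines both smaller routes. Given $\bm G_1$, the smaller instances are
independent, so the expected number of routes is at least
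$c_02^m\cdot(c_02^m)^{j_1-1}\cdot(c_02^m)^{j_2-1}$.

For the third part, run the simulator of Lemma~\ref{lem:base}, together with an independent
\emph{inner} simulator for each $\bm L_x$ and each $\bm R_x$. Every query is passed to one inner
simulator. When an inner simulator looks, we obtain its type by querying the base simulator at
$x$. This simulation is exact. Indeed, we may first replace the base simulator by a draw of
$\bm G_b$, and then replace the inner simulators one at a time by draws of their instances.

Stop the process after the query during which the base simulator looks, if there is one. Let
$\bm N$ be the number of queries made by the algorithm. Let $\bm N'$ be the number of queries
made to the base simulator, which is the number of inner simulators that have looked. From the
viewpoint of the base simulator, the rest of the process is a randomized algorithm. So it looks
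with probability at most $(2/q)\E[\bm N']$.

Likewise, until a given inner simulator looks, the rest of the process is a randomized
algorithm that interacts with it only through queries. By induction, it looks with probability
at most $p=(2/q)^{\lfloor\log_2j\rfloor-1}$ times the expected number of queries it receives.
Summing over the inner simulators gives $\E[\bm N']\le p\,\E[\bm N]$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:const}}

We will embed a $K$-stage instance in a constant number of layers of a cube, and then enlarge
those layers to constant measure. The second step uses the following lemma, which is proved in
Appendix~\ref{app:slab}.

\begin{lemma}\label{lem:slab}
Let $\Sigma=\{z\in\zo^{n_0}:\big||z|-n_0/2\big|\le K\}$ have measure $p\le1/10$. Every
$f\colon\zo^{n_0}\to\zo$ defines a Boolean function $f^*$ on $n_1\le n_0p^{-7}$ variables, where
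$n_1$ does not depend on $f$, such that:
\begin{enumerate}
\item A query to $f^*$ costs at most one query to $f$.
\item If $f$ is $\ell$-monotone and $\ell$ is even, then $f^*$ is $\ell$-monotone.
\item If every $\ell$-monotone function disagrees with $f$ on at least $\delta|\Sigma|$ points
of $\Sigma$, then $f^*$ is $(\delta/10)$-far from $\ell$-monotone.
\end{enumerate}
\end{lemma}

Let $M=(Km)^2$ and $n_0=(K-1)m+M$. Write a point of $\zo^{n_0}$ as $(X,\alpha)$, with
$X\in(\zo^m)^{K-1}$ and $\alpha\in\zo^M$. Given a $K$-stage instance, let $F_t$ consist of the
points of weight $h_t=n_0/2-K+2t-1$ such that $X\in E_t$, registers $1,\ldots,t-1$ have odd
weight, and the other registers have even weight. Let $f$ be the indicator of the union of
these sets.

\paragraph{Type 0.}
Consecutive points of a path differ in exactly two coordinates. By the parity conditions, one
of them is in register $t$ and the other is in $\alpha$. So every path gives a route. For an
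instance of type $0$, Lemmas~\ref{lem:rec} and~\ref{lem:layers} show that $f$ is
$(2K-2)$-monotone. By Lemma~\ref{lem:slab}, so is $f^*$. In particular, $f^*$ is $k$-monotone.

\paragraph{Type 1.}
Let $\gamma=c_0^{K-1}$. The collection in Lemma~\ref{lem:rec} has at most $2^{(K-1)m}$ routes.
So with probability at least $\gamma/2$, it has at least $(\gamma/2)2^{(K-1)m}$ routes. In this
case choose one of them uniformly, together with a uniformly random maximal chain
$(\bm\alpha_j)$ in $\zo^M$. Let
\[
\bm z_t=\big(\bm X^t,\bm\alpha_{h_t-|\bm X^t|}\big)\qquad\text{and}\qquad
\bm z_t'=\big(\bm X^t,\bm\alpha_{h_t-|\bm X^t|+1}\big).
\]
The indices are within $O(\sqrt M)$ of $M/2$, so this is a flow of congestion
$O(\sqrt M/\gamma)$. It stays inside $\Sigma$, which has measure $p=\Theta(K/\sqrt M)$. By
Lemmas~\ref{lem:layers} and~\ref{lem:slab}, the function $f^*$ is $\eps_k$-far from
$k$-monotone for some $\eps_k=\Omega(\gamma/K^2)=2^{-O(k)}$.

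\paragraph{The query bound.}
For large $m$, the function $f^*$ has at most $m^{10}$ variables. Given $n$, let $m$ be the
largest even square with $m^{10}\le n$. Take an $\eps_k$-tester with $Q$ queries, and repeat it
$O(k)$ times to reduce its error to $\gamma/8$. It then rejects instances of type $0$ with
probability at most $\gamma/8$, and instances of type $1$ with probability at least $\gamma/4$.
The third part of Lemma~\ref{lem:rec} gives
\[
\gamma/8\le O(kQ)\cdot(2/q)^{\lfloor\log_2K\rfloor}.
\]
Since $q=\Theta(n^{1/70})$ and $\lfloor\log_2K\rfloor\ge(\log_2k)/3$, we conclude that
$Q=\Omega(n^{(\log_2k)/210})$, where the implied constant depends on $k$. \qed

\appendix

\section{Amplifying a Thin Slab}\label{app:slab}

We prove Lemma~\ref{lem:slab} with an iterated majority, in the style of Valiant's
amplification \cite{Val84}. Talagrand functions are used for a similar purpose in
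\cite{CDLNS24}.

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
Take a complete ternary tree of height $h$, and give each leaf its own block of $n_0$
variables. A leaf has \emph{value} $0$, $1/2$ or $1$ according to whether its block is in a
layer below $\Sigma$, in $\Sigma$, or in a layer above $\Sigma$. An internal node has value $0$,
$1/2$ or $1$ according to whether the values of its children sum to less than, exactly, or more
than $3/2$. All values are monotone functions of the input.

The children of a node of value $1/2$ have values $(1/2,1/2,1/2)$ or a permutation of
$(0,1/2,1)$. When the root has value $1/2$, descend repeatedly to the first child of value
$1/2$, and call the leaf reached \emph{active}. Define $f^*$ to be $f$ applied to the block of
the active leaf when the root has value $1/2$, and $0$ otherwise. The first property is clear.

Let $p_i$ be the probability that a node at height $i$ has value $1/2$, so $p_0=p$. By
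symmetry the values $0$ and $1$ are equally likely. Hence
\[
p_{i+1}=\tfrac32\,p_i(1-p_i)^2+p_i^3,
\]
which is at least $1.2\,p_i$ when $p_i\le1/10$. Let $h$ be the first index with
$p_h\ge1/10$. Since $1.2^7>3$, the tree has at most $p^{-7}$ leaves.

For the second property, consider two comparable inputs that both give some node the value
$1/2$. The two triples of values of its children are comparable and have the same sum, so they
are equal. It follows that comparable inputs with root value $1/2$ have the same active leaf.
For even $\ell$, a chain violating $\ell$-monotonicity of $f^*$ begins and ends with the value
$1$. By monotonicity all of its points have root value $1/2$, and so they share an active leaf.
The blocks of that leaf form a chain violating $\ell$-monotonicity of $f$.

For the third property, note that replacing the block of the active leaf by any point of
$\Sigma$ changes no value in the tree. The inputs with root value $1/2$ are thus partitioned
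into copies of $\Sigma$, each obtained by fixing the blocks of all leaves but one. On every
copy, $f^*$ agrees with $f$. An $\ell$-monotone function remains $\ell$-monotone when variables
are fixed, so it disagrees with $f^*$ on at least a $\delta$ fraction of every copy. The copies
have total measure $p_h\ge1/10$.
\end{proof}

\end{document}
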